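# Quasi-invariance of Gaussian measures for the 1D quintic nonlinear Schrödinger equation in the full range $s>\frac12$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu_s$ be the Gaussian measure on the circle with covariance $(1-\Delta)^{-s}$. We prove that the defocusing quintic Schrödinger equation leaves $\mu_s$ quasi-invariant for every $s>\frac12$, and we identify the density. The range known before was $s>\frac9{10}$. For $s\le\frac12$, no flow made of distributional solutions can leave $\mu_s$ quasi-invariant. In order to have a flow on the support of $\mu_s$, we prove global well-posedness in $H^\sigma(\mathbb T)$ for every $\sigma>0$ and data of any size. This was known for $\sigma>\frac13$, or for small mass. The main new tool is a refined $L^6$ Strichartz inequality on time intervals of length $N^{-\varepsilon}$ at frequency $N$.

## 1. Introduction

This paper concerns the defocusing equation
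$$i\partial_tu+\partial_x^2u=F(u):=|u|^4u,\qquad u|_{t=0}=u_0\in H^\sigma(\mathbb T),\qquad \mathbb T=\mathbb R/2\pi\mathbb Z.\tag{NLS}$$

**Well-posedness for NLS.** Bourgain [B1] proved local well-posedness for all $\sigma>0$. The mass and the Hamiltonian
$$\mathcal H(u)=\tfrac12\|\partial_xu\|_{L^2}^2+\tfrac16\|u\|_{L^6}^6$$
are conserved, so solutions are global for $\sigma\ge1$. After Bourgain's work [B4] below the energy space, the threshold was lowered to $\sigma>\frac25$ by Li–Wu–Xu [LWX] and to $\sigma>\frac13$ by Dodson [D2]. Skouloudis and Yu [SY] reached every $\sigma>0$ for small mass. The large data problem for $\sigma>0$ is listed as open in [D2] and [DFGGL]. We solve it.

**Theorem 1.1.** *For every $\sigma>0$, (NLS) is globally well-posed in $H^\sigma(\mathbb T)$. If $0<\sigma<1$, $\varepsilon>0$ and $\|u_0\|_{H^\sigma}\le R$, its flow $\Phi$ satisfies*
$$\|\Phi(t)u_0\|_{H^\sigma}\le C_{\sigma,R,\varepsilon}\langle t\rangle^{1-\sigma+\varepsilon}.$$

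**Random Gaussian initial data and statement of the result.** Let $(g_k)_{k\in\mathbb Z}$ be independent, with law $\frac1{2\pi}e^{-|z|^2/2}dz$ on $\mathbb C$. Let $\mu_s$ be the law of
$$\phi=\sum_{k\in\mathbb Z}\langle k\rangle^{-s}g_ke^{ikx}.$$
The space $H^\sigma$ has full measure if $\sigma<s-\frac12$, and measure zero otherwise. By Theorem 1.1, the transported measure $\Phi(t)_\#\mu_s$ is therefore defined for every $s>\frac12$.

The systematic study of such transported measures goes back to Tzvetkov [Tz]. For (NLS), quasi-invariance at $s=1$ follows from the invariance of the Gibbs measure [B2]. It was obtained for even integers $s$ in [PTV], and by Knezevitch for $s>\frac32$ in [K1] and for $s>\frac9{10}$ in [K2]; see also [K3]. In [K2], the exponent $\frac9{10}$ is imposed both by the Cauchy theory and by the energy estimates, and the question of the sharp threshold is raised.

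Let $\pi_N$ be the projection on the frequencies $|k|\le N$, and let $\Phi^N$ be the flow of
$$i\partial_tu+\partial_x^2u=\pi_NF(\pi_Nu).\tag{1.1}$$
Define the energy increment
$$\Delta_N(t,u)=\|\pi_N\Phi^N(t)u\|_{H^s}^2-\|\pi_Nu\|_{H^s}^2 .$$

**Theorem 1.2.** *Let $s>\frac12$. For $\mu_s$-almost every $u$, the limit $\Delta(t,u)=\lim_N\Delta_N(t,u)$ exists and is finite for all $t\in\mathbb R$. For every $t$,*
$$\Phi(t)_\#\mu_s=e^{-\frac12\Delta(-t,\cdot)}\mu_s .$$
*In particular $\Phi(t)_\#\mu_s$ and $\mu_s$ are equivalent. Moreover $\Phi^N(t)_\#\mu_s\to\Phi(t)_\#\mu_s$ in total variation.*

The range is optimal, for a simple reason. A distributional solution must belong to $L^5_{\rm loc}$ for $F(u)$ to be locally integrable, and we have the following.

**Proposition 1.3.** *Let $s\le\frac12$. Let $u$ be a jointly measurable random function which lies almost surely in $L^5_{\rm loc}(J\times\mathbb T)$, with $J$ an interval. Then for almost every $t\in J$, the law of $u(t)$ is singular with respect to $\mu_s$.*

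**Overview of the proof and comments.** We use no modified energy for Theorem 1.2. We show that the solution, after a gauge transform, is the linear evolution of $\phi$ plus a remainder which gains almost half a derivative. This gives the almost sure convergence of $\Delta_N$, and that alone implies the theorem.

The decomposition and the Hilbert–Schmidt bounds for Gaussian sums come from Bourgain [B3]. Related smoothing results are in [Mc] and [ST]. Space-time estimates of the energy increment were used for quasi-invariance in [DT] and [TV], among other works.

Theorem 1.1 has three steps.

1. We prove a refined Strichartz inequality on time intervals of length $N^{-\varepsilon}$. On these intervals a lossless $L^6$ bound already follows from [SY]. The new information is that a large $L^6$ norm forces a Euclidean wave packet. The Whitney argument is modelled on the Euclidean ones in [TVV, BV, CaK]. The new point is an induction which combines decoupling with the extraction of wave packets, and which confines the bilinear interactions to a small set of times.
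2. A profile decomposition and Dodson's theorem on $\mathbb R$ [D1] bound the $L^6$ norm of large solutions on these intervals. This scheme is that of Ionescu–Pausader [IP], and of Herr–Kwak [HK] for the cubic equation on $\mathbb T^2$.
3. The $I$-method [CKSTT] gains a fixed power of $N$ on each interval, which pays for their number. In the small mass case, [SY] combines it with short-time estimates in a similar way.

**Further remarks.** We do not prove $L^p$ bounds, $p>1$, on the density. Proposition 1.3 concerns (NLS) itself, and says nothing about renormalized equations for $s\le\frac12$.

**Organization of the paper.** Section 2 collects notations and known results. Section 3 describes the truncated system and states the key convergence result, from which Section 4 deduces Theorem 1.2. That result is proved in Sections 5 and 6. Sections 7 and 8 prove Theorem 1.1 and do not depend on Sections 3–6.

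## 2. Preliminaries

### 2.1. Notations

On $\mathbb T$ and $\mathbb R$ we use the measure $dx/2\pi$. We write $u=\sum u_ke^{ikx}$ on $\mathbb T$ and $\varphi=\int\hat\varphi(\zeta)e^{ix\zeta}d\zeta$ on $\mathbb R$. We set
$$S(t)=e^{it\partial_x^2},\qquad \mathcal Ih(t)=\int_0^tS(t-t')h(t')\,dt',\qquad L^p_J=L^p(J\times\mathbb T).$$

For dyadic $\Lambda$, the operator $P_{\le\Lambda}$ has symbol $\chi_0(k/\Lambda)$. Here $0\le\chi_0\le1$ is smooth, even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We put $P_{>\Lambda}=1-P_{\le\Lambda}$ and $P_\Lambda=P_{\le\Lambda}-P_{\le\Lambda/2}$.

For $b>\frac12$, let $Y^\rho_J$ be the space of restrictions to $J$ of $H^b(\mathbb R;H^\rho(\mathbb T))$. The Bourgain space $X^{\rho,b}_J$ consists of the $u$ with $S(-t)u\in Y^\rho_J$. Unless it is fixed explicitly, $\varepsilon>0$ is arbitrarily small and constants may depend on it.

### 2.2. Known results

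**Theorem 2.1** ([B1]). *If $f$ has spectrum in an interval of length $L\ge1$, then $\|S(t)f\|_{L^6_{[0,2\pi]}}\lesssim L^\varepsilon\|f\|_{L^2}$.*

In particular $X^{\sigma,b}_J\subset L^6_J$ for $\sigma>0$ and bounded $J$.

**Theorem 2.2** ([B1]; see [K2, Appendix A]). *Let $\sigma>0$. There is $b>\frac12$ such that, for every $R$, the Duhamel maps of (NLS) and (1.1) are contractions on a ball of $X^{\sigma,b}_{[-T_R,T_R]}$ for some $T_R>0$, uniformly in $N$ and in $\|u_0\|_{H^\sigma}\le R$. Smooth data give global smooth solutions.*

**Theorem 2.3** (Decoupling [BD]). *Cut $[0,1]$ into $m$ equal intervals $I_j$. If $h_j$ has Fourier support in $\{(\omega,\xi):\xi\in I_j,\ |\omega+\xi^2|\le m^{-2}\}$, then*
$$\Big\|\sum_j h_j\Big\|_{L^6(\mathbb R^2)}\lesssim m^\varepsilon\Big(\sum_j\|h_j\|_{L^6(\mathbb R^2)}^2\Big)^{1/2}.$$

**Theorem 2.4** ([D1]). *Let $\|\varphi\|_{L^2(\mathbb R)}\le M$ and $\tau_\infty\in[-\infty,\infty]$. The equation*
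$$U(\tau)=e^{i\tau\partial^2}\varphi-i\int_{\tau_\infty}^\tau e^{i(\tau-\tau')\partial^2}F(U(\tau'))\,d\tau'$$
*has a global solution with $\|U\|_{L^6(\mathbb R^2)}\le C(M)\|\varphi\|_{L^2}$.*

This is Dodson's uniform space-time bound, combined with the standard local theory for small data and near $\tau=\pm\infty$.

We also use the following consequence of duality and of the Christ–Kiselev lemma [ChK]. Suppose that $\|S(t)f\|_{L^6_J}\le K\|f\|_{L^2}$ for all $f$ with spectrum in a set $\Sigma$, and that $0\in J$. If $P$ is a multiplier supported in $\Sigma$ and bounded by $1$, then
$$\|\mathcal IPh\|_{L^6_J}\lesssim K^2\|h\|_{L^{6/5}_J}.\tag{2.1}$$

### 2.3. The resonant function and the symmetrized derivative

Let $\Gamma=\{\vec k\in\mathbb Z^6:k_1-k_2+\dots-k_6=0\}$, and put
$$\Omega(\vec k)=\sum_{j=1}^6(-1)^{j-1}k_j^2,\qquad \psi_{2s}(\vec k)=\sum_{j=1}^6(-1)^{j-1}\langle k_j\rangle^{2s}.$$
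We say that $k_i$ and $k_j$ are *paired* if $k_i=k_j$ and $i-j$ is odd. A tuple without such a pair is *unpaired*. If one pair is removed, the four other frequencies, suitably ordered, satisfy
$$l_1-l_2+l_3-l_4=0,\qquad \Omega=-2(l_1-l_2)(l_3-l_2).\tag{2.2}$$
So a tuple with a pair and with $\Omega=0$ consists of three pairs, and then $\psi_{2s}=0$.

### 2.4. Quadratic exponential sums

Let $D_\lambda(t)$ be the supremum of $|\sum_{k\in K}e^{i(kx-k^2t)}|$ over $x\in\mathbb R$ and over intervals $K$ of at most $\lambda$ integers.

**Lemma 2.5.** *For $\lambda\ge2$, $R\ge1$ and $T>0$,*
$$D_\lambda(t)\lesssim|t|^{-1/2}+\lambda|t|^{1/2},\qquad \int_{R\lambda^{-2}\le|t|\le T}D_\lambda(t)^4\,dt\lesssim\lambda^2\big(R^{-1}+T\lambda^\varepsilon\big).$$

*Proof.* The first bound is van der Corput's second derivative test [IK, Ch. 8]. It shows that $|t|\le2\pi/\lambda$ contributes $O(\lambda^2/R)$ to the integral.

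For the other times put $\alpha=t/2\pi$. Choose coprime $a,q$ with $1\le q\le\lambda$ and $\eta:=|q\alpha-a|\le1/\lambda$. Then $0<|a|\le2qT$. Weyl's inequality [IK, Ch. 8] gives
$$D_\lambda^2\lesssim\lambda^\varepsilon(\lambda^2/q+\lambda+q)\lesssim\lambda^{2+\varepsilon}/q.$$
If $\eta>0$, choose also coprime $a',q'$ with $q'\le2/\eta$ and $|q'\alpha-a'|\le\eta/2$. The two fractions differ, so $1\le|aq'-a'q|\le q'\eta+\frac12$, and $q'\sim1/\eta$. Weyl's inequality with $q'$ gives $D_\lambda^2\lesssim\lambda^\varepsilon/\eta$. Hence
$$D_\lambda^2\lesssim\lambda^\varepsilon q^{-1}\min\big(\lambda^2,|\alpha-a/q|^{-1}\big).$$
Each fraction thus contributes $O(\lambda^{2+2\varepsilon}q^{-2})$ to the integral. We conclude by summing over $a$ and $q$. ∎

## 3. Truncated system and energy increments

In Sections 3–6 we assume Theorem 1.1. Apart from the proof of Proposition 1.3, we fix there $s>\frac12$ and $0<\sigma<\min(\frac12,s-\frac12)$, and we view $\mu_s$ as a measure on $H^\sigma$. The next two lemmas are as in [K2].

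**Lemma 3.1.** *For $u_0\in H^\sigma$ and $T>0$, we have $\Phi^N(\cdot)u_0\to\Phi(\cdot)u_0$ in $X^{\sigma,b}_{[-T,T]}$.*

*Proof.* Call the two solutions $u^{(N)}$ and $u$. Apply Theorem 2.2 with $R=1+\sup_{|t|\le T}\|u(t)\|_{H^\sigma}$. On an interval $J$ of the local theory centered at $t_0$, and provided $\|u^{(N)}(t_0)\|_{H^\sigma}\le R$, the contraction property gives
$$\|u-u^{(N)}\|_{X^{\sigma,b}_J}\lesssim\|(u-u^{(N)})(t_0)\|_{H^\sigma}+\|(1-\pi_N)u\|_{X^{\sigma,b}_J}+\big\|(1-\pi_N)\big(u-S(t-t_0)u(t_0)\big)\big\|_{X^{\sigma,b}_J}.$$
The last two terms tend to $0$. We iterate over finitely many overlapping intervals. ∎

**Lemma 3.2.** *We have $\Phi^N(t)_\#\mu_s=G_{N,t}\,\mu_s$, where $G_{N,t}=e^{-\frac12\Delta_N(-t,\cdot)}$.*

*Proof.* Both $\mu_s$ and $\Phi^N(t)$ are products with respect to the low and high modes. On $|k|>N$ the flow rotates each Gaussian, and so preserves the measure. On $|k|\le N$ it is Hamiltonian and preserves Lebesgue measure, with respect to which the marginal of $\mu_s$ has density proportional to $e^{-\frac12\|u\|_{H^s}^2}$. ∎

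Let $u^N=\pi_N\Phi^N(\cdot)u$. Differentiating $\|u^N\|_{H^s}^2$ and symmetrizing gives
$$\Delta_N(t,u)=-\frac13\operatorname{Im}\int_0^t\sum_{\vec k\in\Gamma}\psi_{2s}(\vec k)\,u^N_{k_1}\overline{u^N_{k_2}}\cdots\overline{u^N_{k_6}}\,d\tau .\tag{3.1}$$

**Proposition 3.3.** *For $\mu_s$-almost every $u$, the sequence $\Delta_N(t,u)$ has a finite limit for every $t\in\mathbb R$.*

We postpone the proof to Section 6.

## 4. Proof of the quasi-invariance

*Proof of Theorem 1.2, assuming Theorem 1.1 and Proposition 3.3.* The densities $G_{N,t}$ converge almost everywhere to $G_t:=e^{-\frac12\Delta(-t,\cdot)}>0$. Since $G_{N,t}(\Phi^N(t)u)=e^{\frac12\Delta_N(t,u)}$, Lemma 3.2 gives
$$\int_{\{G_{N,t}>K\}}G_{N,t}\,d\mu_s=\mu_s\big(\Delta_N(t,\cdot)>2\log K\big)\le\mu_s\Big(\sup_{N'}\Delta_{N'}(t,\cdot)>2\log K\Big).$$
The right side does not depend on $N$, and it tends to $0$ as $K\to\infty$. The densities are therefore uniformly integrable, so $G_{N,t}\to G_t$ in $L^1(\mu_s)$.

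For $h$ bounded and continuous on $H^\sigma$, Lemma 3.1 and dominated convergence now yield
$$\int h\circ\Phi(t)\,d\mu_s=\lim_N\int h\,G_{N,t}\,d\mu_s=\int h\,G_t\,d\mu_s.\qquad∎$$

*Proof of Proposition 1.3.* By Fubini's theorem, for almost every $t$ we have $u(t)\in L^5(\mathbb T)\subset L^2(\mathbb T)$ almost surely. But $\mu_s(L^2)=0$ when $s\le\frac12$. ∎

## 5. Counting bounds and multilinear estimates

Let $\vec N=(N_1,\dots,N_6)$ be dyadic. We write $N_{(1)}\ge\dots\ge N_{(6)}$ for its rearrangement and $\bar N=N_{(1)}$. For $\kappa\in\mathbb Z$, put
$$\Gamma_\kappa=\{\vec k\in\Gamma:\ \Omega(\vec k)=\kappa,\ N_j\le\langle k_j\rangle<2N_j\text{ for all }j\}.$$
This set is empty unless $N_{(2)}\sim\bar N$ and $|\kappa|\lesssim\bar N^2$.

Given $f^1,\dots,f^6$, we write $f(\vec k)=f^1_{k_1}\overline{f^2_{k_2}}\cdots\overline{f^6_{k_6}}$. In Sections 5 and 6, $\|f^j\|_2$ and $\|f^j\|_\infty$ denote the $\ell^2$ and $\ell^\infty$ norms of the coefficients on $N_j\le\langle k\rangle<2N_j$.

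**Lemma 5.1.** *The following hold uniformly in $\kappa$.*

*(a) $\sum_{\Gamma_\kappa}|f(\vec k)|\lesssim\bar N^\varepsilon\prod_j\|f^j\|_2$.*

*(b) Let $\kappa\ne0$, and restrict the sum in (a) to tuples where two given indices are paired. Then, for any two of the four other indices, $\|f^j\|_2$ may be replaced by $\|f^j\|_\infty$.*

*(c) For any distinct $j_1,j_2,j_3$, the set $\Gamma_\kappa$ contains $O(\bar N^\varepsilon N_{j_1}N_{j_2}N_{j_3})$ unpaired tuples.*

*Proof.* (a) Write the sum as the integral over $\mathbb T^2$ of $e^{it\kappa}$ times six linear waves or their conjugates. Then use Hölder's inequality and Theorem 2.1.

(b) By (2.2) and the divisor bound, the differences between the four other frequencies take $O(\bar N^\varepsilon)$ values. Fix them, and use Cauchy–Schwarz in the paired frequency and in $l_2$.

(c) Fix the three chosen frequencies. If the indices of the other three have mixed parities, these frequencies solve $x-y+z=l$ and $x^2-y^2+z^2=q$. Then $2(x-l)(z-l)=l^2-q$, and this number is nonzero because there is no pair. The divisor bound applies. If the parities agree, we use the divisor bound in $\mathbb Z[e^{2i\pi/3}]$; see [K2, Section 6]. ∎

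**Lemma 5.2.** *Almost surely, the following holds for every $\varepsilon>0$, with constants depending on $\phi$ and $\varepsilon$. First, $|\phi_k|\lesssim\langle k\rangle^{\varepsilon-s}$.*

*Second, let $(m,r)$ be $(1,0)$ or $(\psi_{2s},2s)$, and let $Z\subset\{1,\dots,6\}$. Take $f^j=\pi_N\phi$ for $j\in Z$, and let the other $f^j$ be arbitrary. Then, for all $N,\vec N,\kappa$ and distinct $j_1,j_2,j_3$,*
$$\Big|\sum_{\vec k\in\Gamma_\kappa\ \rm unpaired}m(\vec k)f(\vec k)\Big|\lesssim\bar N^{r+\varepsilon}(N_{j_1}N_{j_2}N_{j_3})^{1/2}\prod_{j\in Z}N_j^{-s}\prod_{j\notin Z}\|f^j\|_2 .$$

*Proof.* The first claim follows from the Borel–Cantelli lemma.

For the second, Cauchy–Schwarz bounds the left side by $X\prod_{j\notin Z}\|f^j\|_2$. Here $X$ is the $\ell^2$ norm, in the variables $(k_j)_{j\notin Z}$, of the sum over $(k_j)_{j\in Z}$ of $m$ times the Gaussian factors. It depends only on $\phi$.

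No monomial contains both $g_k$ and $\bar g_k$. Distinct monomials are therefore orthogonal, and each one arises from a bounded number of tuples. By Lemma 5.1(c),
$$\mathbb EX^2\lesssim\bar N^{2r+\varepsilon}N_{j_1}N_{j_2}N_{j_3}\prod_{j\in Z}N_j^{-2s}.$$
Hypercontractivity [Ja, Ch. 5] gives $\|X\|_{L^p}\lesssim_p\|X\|_{L^2}$ for all $p<\infty$. For each $\bar N$ there are $O(\bar N^4)$ variables $X$, since only $\min(N,2\bar N)$ matters. Chebyshev's inequality with $p$ large and the Borel–Cantelli lemma finish the proof. ∎

## 6. Nonlinear smoothing and convergence of the energy increments

Fix $T>0$, and fix $\phi\in H^\sigma$ satisfying Lemma 5.2. Constants may depend on $\phi$ and $T$, but not on $N$. Set
$$\delta=\frac{\sigma}{20s+4}<\frac1{28},\qquad \eta=\frac{\sigma\delta}{10},$$
so that $s-\eta>\frac12$. Decrease $b$ so that $0<2b-1\le\eta/4$. Let $\chi\in C_c^\infty(\mathbb R)$ be equal to $1$ on $[-T,T]$, and write $Y^\rho=Y^\rho_{[-T,T]}$.

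### 6.1. Nonlinear smoothing

Put $u^N=\pi_N\Phi^N(\cdot)\phi$ and $\theta(t)=3\int_0^t\|u^N\|_{L^4}^4\,d\tau$. Define $a$ and $v$ by
$$a=e^{i\theta}S(-t)u^N=\pi_N\phi+v .$$
Then $v(0)=0$, and for $|k_6|\le N$,
$$i\partial_tv_{k_6}=\sum_{k_1,\dots,k_5:\ \vec k\in\Gamma}\mathfrak c(\vec k)\,e^{-it\Omega(\vec k)}a_{k_1}\bar a_{k_2}a_{k_3}\bar a_{k_4}a_{k_5},\tag{6.1}$$
where $\mathfrak c(\vec k)=1-\#\{j\in\{1,3,5\}:k_j=k_6\}$.

**Proposition 6.1.** *The remainder $v$ is bounded in $Y^{s-\eta}$, uniformly in $N$.*

*Proof.* By Lemma 3.1, $u^N$ is bounded in $X^{\sigma,b}_{[-T,T]}\subset L^6_{[-T,T]}$. So $e^{i\theta}$ is bounded in $W^{1,3/2}(-T,T)\subset H^b(-T,T)$, and $v$ is bounded in $Y^\sigma$. It now suffices to show that a bound in $Y^\rho$, with $\sigma\le\rho\le s-\eta$, implies a bound in $Y^{\rho'}$, where $\rho'=\min(\rho+\eta,s-\eta)$.

Extend $v$ to all times, and write
$$v(t)=\int e^{it\lambda}v^\lambda\,d\lambda,\qquad p(\lambda)=\|v^\lambda\|_{H^\rho},\qquad \|p\|_{L^1}\lesssim\|\langle\lambda\rangle^bp\|_{L^2}\lesssim1 .\tag{6.2}$$
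Split (6.1) into dyadic blocks $\vec N$, and replace each of its five inputs by $\pi_N\phi$ or by $v$. Let $N_*\ge N_{**}$ be the two largest among $N_1,\dots,N_5$, so that $N_6\lesssim N_*$. Integration in time maps $H^{b-1}(\mathbb R)$ into $H^b(-T,T)$. It is therefore enough to bound each piece, multiplied by $\chi$, by $N_*^{-\eta/2}$ in $H^{b-1}(\mathbb R;H^{\rho'})$.

Let $B$ be the supremum of $|\sum_{\Gamma_\kappa}\mathfrak c(\vec k)f(\vec k)|$ over $\kappa$ and over the following choices: $f^j=\pi_N\phi$ at the Gaussian inputs, $\|f^j\|_{H^\rho}\le1$ at the $v$-inputs, and $\|f^6\|_2\le1$. At every input,
$$\|f^j\|_2\lesssim N_j^{-\sigma},\qquad\|f^j\|_\infty\lesssim N_j^{-\rho}.\tag{6.3}$$
After inserting (6.2), the piece is a superposition, with integrable weight, of functions $\chi(t)\sum_\kappa e^{it(\lambda-\kappa)}h_\kappa$ with $\|h_\kappa\|_{L^2}\le B$. Its norm is thus at most a constant times
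$$N_6^{\rho'}B\,\sup_\lambda\Big(\sum_{|\kappa|\lesssim N_*^2}\langle\lambda-\kappa\rangle^{2b-2}\Big)^{1/2}\lesssim N_6^{\rho'}N_*^{\eta/4}B .\tag{6.4}$$
By Lemma 5.1(a), we may assume that $N_*$ is large.

*Case 1: an input of size $N_*$ is $v$, and $N_{**}>N_*^\delta$.* Lemma 5.1(a) gives $B\lesssim N_*^{\varepsilon-\rho-10\eta}$, which is enough in (6.4).

*Case 2: an input of size $N_*$ is $v$, and $N_{**}\le N_*^\delta$.* Let $k_j$ be the large input frequency. If $j$ is even, then $|\Omega|\gtrsim N_*^2$. If $j$ is odd, then either $k_j=k_6$ and $\mathfrak c=0$, or $|\Omega|\gtrsim N_*$.

Fix the four small frequencies, in $O(N_*^{4\delta})$ ways. Peetre's inequality gives $\|e^{-it\Omega}A\|_{H^{b-1}_t}\lesssim\langle\Omega\rangle^{b-1}\|A\|_{H^b_t}$, and $H^b(\mathbb R)$ is an algebra. Summing squares in $k_6$, we bound the piece directly by $N_*^{\rho'-\rho+4\delta+b-1}\le N_*^{-1/4}$.

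*Case 3: an input of size $N_*$ is Gaussian.* By (6.4), it suffices to prove
$$B\lesssim N_*^\varepsilon\big(N_*^{-s}+N_6^{-\rho}N_*^{-\sigma}\big).\tag{6.5}$$

On unpaired tuples $\mathfrak c=1$. Let $N_v$ be the product of the sizes of the $v$-inputs. If $N_v\ge N_*$, Lemma 5.1(a) gives $N_*^{\varepsilon-\sigma}N_v^{-\rho}\le N_*^{\varepsilon-\sigma-\rho}$. Otherwise we use Lemma 5.2, with $j_1,j_2,j_3$ among the four other inputs. It gives
$$N_*^{\varepsilon-s}N_v^{\max(\frac12-\rho,0)}\le N_*^{\varepsilon}\max\big(N_*^{-s},N_*^{-\sigma-\rho}\big).$$

Next, suppose that two inputs are paired and $k_6$ is not. Then $\kappa\ne0$ by (2.2), so Lemma 5.1(b) applies. If the large Gaussian input is outside the pair, we put it in $\ell^\infty$ and obtain $N_*^{\varepsilon-s}$. If it is in the pair, it contributes $N_*^{-\sigma}$. One of the three inputs outside the pair then has size $\gtrsim N_6$, and it contributes $N_6^{-\rho}$.

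Finally, suppose that $k_6$ is paired and $\mathfrak c\ne0$. Then two odd inputs equal $k_6$, say $k_1=k_3=k_6$. For fixed $k_6$,
$$\sum_{k_2,k_4,k_5}|f^2_{k_2}f^4_{k_4}f^5_{k_5}|\lesssim N_*^\varepsilon\|f^2\|_2\|f^4\|_2\|f^5\|_2 .$$
Indeed, by (2.2) the sum has $O(N_*^\varepsilon)$ terms when $\kappa\ne0$. When $\kappa=0$ we have $\{k_2,k_4\}=\{k_5,k_6\}$, and Cauchy–Schwarz applies. The sum in $k_6$ contributes $\|f^1\|_\infty\|f^3\|_2$. Since $N_1=N_3=N_6$, the bounds (6.3) give $N_*^{\varepsilon-\sigma}N_6^{-\rho}$. This proves (6.5). ∎

### 6.2. Proof of Proposition 3.3

Split (3.1) into dyadic blocks. Each block is a finite sum, so it converges as $N\to\infty$ by Lemma 3.1. It suffices to bound each block by $\bar N^{-\eta}$, uniformly in $N$ and $|t|\le T$.

The gauge factor cancels in (3.1), so the integrand is $\sum\psi_{2s}e^{-i\tau\Omega}a_{k_1}\cdots\bar a_{k_6}$. Insert a factor $\chi(\tau)$, expand $a=\pi_N\phi+v$, and use (6.2) with $\rho=s-\eta$. Any set of tuples in the block then contributes at most a constant times $BW$, where
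$$W=\int q(\lambda)\sum_{\kappa\in\mathcal K}\langle\lambda-\kappa\rangle^{-1}\,d\lambda .$$
The notation is as follows.

- $\mathcal K$ is the set of values of $\Omega$ on these tuples.
- $q$ is a convolution of $|\hat\chi|$ with copies of $p(\pm\cdot)$, so that $\|\langle\lambda\rangle^bq\|_{L^2}\lesssim1$.
- $B$ is the supremum of $|\sum\psi_{2s}(\vec k)f(\vec k)|$, summed over those of the tuples lying in $\Gamma_\kappa$. The supremum is over $\kappa$, with $f^j=\pi_N\phi$ at the Gaussian factors and $\|f^j\|_{H^\rho}\le1$ at the others.

The bounds (6.3) now hold for all six factors. We always have $W\lesssim\log(2\bar N)$. If $|\kappa|\gtrsim\bar N^2$ on $\mathcal K$, we have the better bound
$$W\lesssim(\#\mathcal K)^{1/2}\bar N^{-1}\log(2\bar N).\tag{6.6}$$
Indeed, the region $|\lambda|\ll\bar N^2$ gives $\#\mathcal K\cdot\bar N^{-2}$, and $\#\mathcal K\lesssim\bar N^2$. On its complement $\|q\|_{L^2}\lesssim\bar N^{-1}$, while Schur's test gives $\|\sum_{\mathcal K}\langle\cdot-\kappa\rangle^{-1}\|_{L^2}\lesssim(\#\mathcal K)^{1/2}\log(2\bar N)$.

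We may again assume that $\bar N$ is large.

*Case 1: $N_{(3)}>\bar N^\delta$.* For unpaired tuples, use Lemma 5.2 with the three smallest sizes. Since $\rho>\frac12$,
$$B\lesssim\bar N^{2s+\varepsilon}(N_{(4)}N_{(5)}N_{(6)})^{1/2}\prod_jN_j^{-\rho}\lesssim\bar N^{2\eta+\varepsilon}N_{(3)}^{-\rho}\le\bar N^{\varepsilon-8\eta}.$$
For tuples with a pair we may assume $\kappa\ne0$, since otherwise $\psi_{2s}=0$. The two largest frequencies outside the pair have comparable size $L$, and $|\psi_{2s}|\lesssim L^{2s}$. Put them in $\ell^\infty$ in Lemma 5.1(b). One of the four $\ell^2$ factors has size at least $N_{(3)}$, so
$$B\lesssim\bar N^\varepsilon L^{2\eta}N_{(3)}^{-\sigma}\lesssim\bar N^{\varepsilon-8\eta}.$$

*Case 2: $N_{(3)}\le\bar N^\delta$.* There are $O(\bar N^{4\delta})$ choices for the four small frequencies. Let $k_i,k_j$ be the two large ones.

- If they are paired, then $|\psi_{2s}|\lesssim\bar N^{2s\delta}$. Hence $B\lesssim\bar N^{(2s+4)\delta-2\sigma}\le\bar N^{-\sigma}$.
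- If $i-j$ is odd and $k_i\ne k_j$, the mean value theorem gives $|\psi_{2s}|\lesssim\bar N^{2s-1+\delta}$. The small frequencies and $\kappa$ determine $k_i$ and $k_j$. Hence $B\lesssim\bar N^{2\eta+5\delta-1}$.
- If $i-j$ is even, the small frequencies and $\kappa$ leave at most two choices for $(k_i,k_j)$, so $B\lesssim\bar N^{2\eta+4\delta}$. Here $|\Omega|\sim\bar N^2$ and $\#\mathcal K\lesssim\bar N^{1+4\delta}$. By (6.6), $BW\lesssim\bar N^{2\eta+6\delta-\frac12+\varepsilon}$.

In every case $BW\lesssim\bar N^{-\eta}$. ∎

## 7. A refined Strichartz estimate

From now on $\|\cdot\|_2$ is the $L^2$ norm. Let $Q\ge2$ be dyadic, and put $J_Q=[-1/Q,1/Q]$. A *dyadic interval* is a set $I=[jL,(j+1)L)\cap\mathbb Z$ with $j\in\mathbb Z$ and $L$ a power of two, $L\ge Q$. We write $f_I$ for the sharp frequency projection of $f$ on $I$.

An *atom* of scale $\lambda$ and time $t_0\in J_Q$ is a function $\mathfrak a$ with coefficients
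$$\mathfrak a_k=\lambda^{-1/2}\,\mathbf 1_I(k)\,e^{-ikx_0+ik^2t_0},$$
where $I$ is a dyadic interval of length $\lambda$ and $x_0\in\mathbb T$. Define
$$\beta(f)=\sup_{\mathfrak a}|\langle f,\mathfrak a\rangle|=\sup_I|I|^{-1/2}\|S(t)f_I\|_{L^\infty_{J_Q}}\le\|f\|_2 .$$

Fix a real Schwartz function $w_0$ with $w_0\ge1$ on $[-1,1]$ and spectrum in $[-\frac1{10},\frac1{10}]$. Put
$$w(t)=w_0(Q^2t),\qquad \|f\|_{\rm St}=\|w\,S(t)f\|_{L^6(\mathbb R\times\mathbb T)}.$$

**Theorem 7.1.** *For every $A\ge1$ there are $c,C>0$ such that, for all $Q$ and all $f$ with spectrum in an interval of length at most $Q^A$,*
$$\|f\|_{\rm St}\le C\beta(f)^{1/6}\|f\|_2^{5/6}+CQ^{-c}\|f\|_2 .\tag{$R_A$}$$

Constants in this section may depend on $A$.

### 7.1. Tools

**Extraction of atoms.** Let $f$ have spectrum in a dyadic interval, or in $[-L,L)$ with $L\ge Q$ dyadic. For every $\vartheta>0$ we can write
$$f=\sum_{i\le n}c_i\mathfrak a_i+r,\qquad n\le\vartheta^{-2},\qquad |c_i|\le\|f\|_2,\qquad\|r\|_2\le\|f\|_2,\qquad\beta(r)\le\vartheta\|f\|_2,\tag{7.1}$$
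with all spectra in the same interval. Indeed, as long as the remainder $r$ has $\beta(r)>\vartheta\|f\|_2$, subtract $\langle r,\mathfrak a\rangle\mathfrak a$ for an atom with $|\langle r,\mathfrak a\rangle|>\vartheta\|f\|_2$. By nesting, the atom can be chosen with spectrum in the given interval. Each step lowers $\|r\|_2^2$ by more than $\vartheta^2\|f\|_2^2$.

**Concentration of atoms in time.** Let $\mathfrak a$ have scale $\lambda\le Q^{A+1}$ and time $t_0$. Then $\|S(t)\mathfrak a\|_{L^6_x}^6\le\lambda^{-2}D_\lambda(t-t_0)^4$. By Lemma 2.5 and $D_\lambda\le\lambda$, for $R\ge1$,
$$\|S(t)\mathfrak a\|_{L^6_{J_Q}}\lesssim1,\qquad\int_{t\in J_Q,\ |t-t_0|\ge R\lambda^{-2}}\|S(t)\mathfrak a\|_{L^6_x}^6\,dt\lesssim R^{-1}+Q^{-1/2}.\tag{7.2}$$

**Decoupling.** If the spectrum of $f$ lies in $m$ consecutive dyadic intervals $I_j$ of equal length, then
$$\|f\|_{\rm St}\lesssim m^\varepsilon\Big(\sum_j\|f_{I_j}\|_{\rm St}^2\Big)^{1/2}.\tag{7.3}$$
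To see this, note that $wS(t)f$ has space-time spectrum within $Q^2/10$ of the parabola, and that $|I_j|\ge Q$. Apply Theorem 2.3 to $w_0(x/X)\,wS(t)f$ after a Galilean transformation and a parabolic scaling, and let $X\to\infty$.

**Whitney pairs.** Let $I,I'$ be dyadic intervals of the same length $L$. Write $I\sim I'$ if their parents are equal or adjacent and, when $L>Q$, the intervals $I,I'$ are neither equal nor adjacent. The products $I\times I'$ with $I\sim I'$ partition $\mathbb Z^2$, and each $I$ has $O(1)$ partners. On $I\times I'$ we have $|k-k'|<4L$, and also $|k-k'|>L$ if $L>Q$.

**Lemma 7.2.** *Let $I\sim I'$ have length $L>Q$. Let $f,f'$ have spectra in $I,I'$ and unit $L^2$ norms. Then*
$$\|S(t)f\,S(t)f'\|_{L^2_E}^2\lesssim\begin{cases}L^{-1}+|E|&\text{if $E$ is an interval},\\ L^{-1}+LQ^{-1/2}|E|&\text{if $E\subset J_Q$ is measurable}.\end{cases}$$

*Proof.* By Plancherel's theorem in $x$, it suffices to bound, for each $n$, the squared norm of the operator
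$$\mathcal T:\ell^2\to L^2(E),\qquad (a_k)\mapsto\sum_{k\in I\cap(n-I')}a_ke^{-it\omega_k},\qquad\omega_k=k^2+(n-k)^2 .$$
The $\omega_k$ are $L$-separated. The first bound is thus the classical mean value inequality for exponential sums [MV].

For the second, cut $E$ into the sets $E\cap[m/L,(m+1)/L)$, and decompose $\mathcal T\mathcal T^*$ accordingly. By the first bound, the blocks with $|m-m'|\le1$ sum to an operator of norm $O(L^{-1})$. On the other blocks $1/L\le|t-t'|\le2/Q$. There the kernel is at most $D_L(2(t-t'))\lesssim LQ^{-1/2}$, by Lemma 2.5. ∎

### 7.2. Proof of Theorem 7.1

For $f$ with spectrum in a given dyadic interval of length $L$, put
$$[f]^3=\|f\|_2^2\;L^{-1/2}\|S(t)f\|_{L^\infty_{J_Q}}.$$
Let $(B_A)$ be the following statement: there is $c>0$ such that, whenever $I\sim I'$ have length $L\le Q^A$ and $f,f'$ have spectra in $I,I'$,
$$\|w^2S(t)f\,S(t)f'\|_{L^3(\mathbb R\times\mathbb T)}\lesssim[f][f']+Q^{-c}\|f\|_2\|f'\|_2 .\tag{$B_A$}$$
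We prove $(B_1)$, then $(B_A)\Rightarrow(R_A)$, then $(R_A)\Rightarrow(B_{A+\gamma})$ with $\gamma=\frac1{400}$. The theorem follows in finitely many steps.

Two remarks apply throughout. The times outside $J_Q$ contribute $O(Q^{-1}\|f\|_2\|f'\|_2)$ to $(B_A)$, by the rapid decay of $w_0$. Also, if $E\subset J_Q$, then by Hölder's inequality
$$\|w^2S(t)f\,S(t)f'\|_{L^2_E}^2\lesssim L^{-1}\|f\|_2^2\|f'\|_2^2\quad\Longrightarrow\quad\|w^2S(t)f\,S(t)f'\|_{L^3_E}\lesssim[f][f'].\tag{7.4}$$

**Step 1: $(B_1)$.** Here $L=Q$. The hypothesis of (7.4) holds with $E=J_Q$, because $\|S(t)f\|_{L^\infty_x}^2\le Q\|f\|_2^2$ and $\int w^4\lesssim Q^{-2}$.

**Step 2: $(B_A)\Rightarrow(R_A)$.** Let $\|f\|_2=1$, $\beta=\beta(f)$ and $u_I=S(t)f_I$. We have
$$(wS(t)f)^2=\sum_{I\sim I'}w^2u_Iu_{I'},$$
and only lengths $L\le Q^A$ occur.

Fix $n_0\in I+I'$. On the space-time spectrum $(\omega,n)$ of $w^2u_Iu_{I'}$ we have $|n-n_0|\le2L$. The quantity $\zeta=-\omega-n^2/2$ is within $Q^2/5$ of some $(k-k')^2/2$. So $\zeta\in[L^2/4,9L^2]$ if $L>Q$, and $|\zeta|\le9Q^2$ if $L=Q$.

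Choose smooth cutoffs $\chi_1((n-n_0)/L)\chi_2(\zeta/L^2)$ equal to $1$ on these sets, with $\chi_2$ vanishing near $0$ when $L>Q$. Their supports have bounded overlap. Their kernels are bounded in $L^1$, since each cutoff is one of two fixed bump functions after a Galilean transformation and a scaling. Interpolating between $\ell^2L^2\to L^2$ and $\ell^1L^\infty\to L^\infty$, as in [TVV], gives
$$\|f\|_{\rm St}^3\lesssim\sum_{I\sim I'}\|w^2u_Iu_{I'}\|_{L^3}^{3/2}.$$

Write $f_I=f_I^\sharp+f_I^\flat$, where $f_I^\sharp$ keeps the coefficients with $|f_k|>\beta^{-1}L^{-1/2}$. By $(B_A)$,
$$\|f\|_{\rm St}^3\lesssim\sum_I\big([f_I^\sharp]^3+[f_I^\flat]^3\big)+Q^{-3c/2}\log Q .$$
Let $b_I=L^{-1/2}\sum_k|(f_I^\sharp)_k|$. Then $[f_I^\sharp]^3\le b_I$, and summing over dyadic $L$,
$$\sum_Ib_I\le\sum_k|f_k|\sum_{L>(\beta|f_k|)^{-2}}L^{-1/2}\lesssim\beta .$$
In particular,
$$L^{-1/2}\|S(t)f_I^\flat\|_{L^\infty_{J_Q}}\le\min\big(\beta+b_I,\|f_I^\flat\|_2\big)\lesssim\beta^{3/4}\|f_I^\flat\|_2^{1/4}.$$
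By Hölder's inequality on $I$,
$$\sum_I[f_I^\flat]^3\lesssim\beta^{3/4}\sum_I\|f_I^\flat\|_2^{9/4}\le\beta^{3/4}\sum_k|f_k|^{9/4}\sum_{L\le(\beta|f_k|)^{-2}}L^{1/8}\lesssim\beta^{1/2}.$$
This gives $(R_A)$.

**Step 3: $(R_A)\Rightarrow(B_{A+\gamma})$.** Let $Q<L\le Q^{A+\gamma}$ and $\|f\|_2=\|f'\|_2=1$. Cut $I$ into at most $2Q^\gamma$ dyadic intervals $I_j$ of equal length at most $Q^A$. Apply (7.1) to each $f_{I_j}$ with $\vartheta=Q^{-\gamma}$. By $(R_A)$, the remainders satisfy
$$\|r_j\|_{\rm St}\lesssim(Q^{-\gamma/6}+Q^{-c})\|f_{I_j}\|_2.$$
Using (7.3), we obtain $c'>0$ and a decomposition
$$f=f^{\rm at}+r,\qquad\|r\|_{\rm St}\lesssim Q^{-c'},\qquad\|f^{\rm at}\|_2\le2.$$
Here $f^{\rm at}$ is a combination of at most $2Q^{3\gamma}$ atoms, with spectra in $I$ and coefficients bounded by $1$.

Decompose $f'$ in the same way. By Theorem 2.1 and Hölder's inequality, the terms containing a remainder contribute $O(Q^{\varepsilon-c'})$ in $L^3$.

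Put $R=Q^{1/8}$. Let $E$ be the set of $t\in J_Q$ lying within $R^3L^{-2}$ of the time of one of the atoms. Then $|E|\lesssim Q^{1/2}L^{-2}$. By Lemma 7.2 and (7.4), the contribution of $E$ to the left side of $(B_{A+\gamma})$ is $O([f][f'])$.

It remains to estimate the products $S(t)\mathfrak a\,S(t)\mathfrak a'$ on $J_Q\setminus E$, where $\mathfrak a$ comes from $f$ and $\mathfrak a'$ from $f'$. Say that $\mathfrak a$ has the larger scale $\lambda$, and has time $t_0$. Let $E_0=\{|t-t_0|\le R\lambda^{-2}\}$.

- On $J_Q\setminus E_0$, the $L^3$ norm of the product is $O(R^{-1/6})$, by (7.2).
- If $\lambda\ge L/R$, then $E_0\cap J_Q\subset E$, and nothing more is needed.
- If $\lambda<L/R$, the product is bounded pointwise by $\lambda$. The first bound of Lemma 7.2 and $\lambda\ge Q$ give
$$\|S(t)\mathfrak a\,S(t)\mathfrak a'\|_{L^3_{E_0}}^3\lesssim\lambda\big(L^{-1}+R\lambda^{-2}\big)\lesssim R^{-1}.$$

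Summing over the pairs of atoms gives $O(Q^{6\gamma-1/48})$, and this exponent is negative. ∎

## 8. Construction of a global flow

### 8.1. High frequencies in $L^6$

**Lemma 8.1.** *Let $u$ be a smooth solution on an interval $J$ with $|J|\le1$ and $\|u\|_{L^6_J}\le\Theta$. Put $a_\nu=\sup_J\|P_\nu u(t)\|_2$. For every $\varepsilon>0$ there is $c>0$ such that*
$$\|P_{>\Lambda}u\|_{L^6_J}\lesssim_{\Theta,\varepsilon}\Lambda^{-1}+\sum_{\nu\ge c\Lambda}\nu^\varepsilon a_\nu,$$
*where the sum is over dyadic $\nu\ge2$.*

*Proof.* We may assume that $\Lambda$ is large. Let $\alpha=\varepsilon/2$. Cut $J$ into $O(\nu^{6\alpha})$ intervals $J'$ with $\|u\|_{L^6_{J'}}\le\Theta\nu^{-\alpha}$. Since $P_\nu F(P_{\le\nu/32}u)=0$, Theorem 2.1 and (2.1) give
$$\|P_\nu u\|_{L^6_{J'}}\lesssim\nu^\alpha\big(a_\nu+\nu^{-4\alpha}\|P_{>\nu/32}u\|_{L^6_{J'}}\big).$$
Sum the sixth powers over $J'$, and then sum the resulting norms over $\nu$. With $d_\Lambda=\sup_{\nu\ge\Lambda}\|P_{>\nu}u\|_{L^6_J}\lesssim\Theta$, we obtain
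$$d_\Lambda\lesssim\sum_{\nu>\Lambda}\nu^\varepsilon a_\nu+\Lambda^{-3\alpha}d_{\Lambda/32}.$$
It remains to iterate this inequality $\lceil1/(3\alpha)\rceil$ times. ∎

### 8.2. A large data bound on short intervals

**Proposition 8.2.** *For every $M>0$ there is $\Theta=\Theta(M)$ with the following property. Let $\sigma,\varepsilon\in(0,1)$, and let $N$ be dyadic and large in terms of $M,\sigma,\varepsilon$. Let $u$ be a smooth solution on an interval $J$ with*
$$|J|\le N^{-\varepsilon},\qquad\|u\|_2\le M,\qquad\sup_J\|u(t)\|_{H^\sigma}\le N^\sigma .$$
*Then $\|u\|_{L^6_J}\le\Theta$.*

We argue by contradiction, and first set up the tools. Consider dyadic $N_n\to\infty$ and $J_n=[0,T_n]$ with $T_n\le N_n^{-\varepsilon}$. Let $Q_n$ be the largest dyadic number not exceeding $N_n^{\varepsilon/2}$, and let $\Pi_n=P_{\le N_n^3}$. Apply Theorem 7.1 with $A=7/\varepsilon$, and then (2.1). For large $n$ and $f$ with spectrum in $[-2N_n^3,2N_n^3]$,
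$$\|S(t)f\|_{L^6_{J_n}}\lesssim\|f\|_2,\qquad\|\mathcal I\Pi_nh\|_{L^6_{J_n}}\lesssim\|h\|_{L^{6/5}_{J_n}} .\tag{8.1}$$

A *frame* is a sequence $(\lambda_n,\xi_n,t_n,x_n)$ with
$$Q_n\le\lambda_n\le4N_n^2,\qquad\xi_n\in\mathbb Z,\quad|\xi_n|\le4N_n^2,\qquad|t_n|\le1/Q_n,\qquad x_n\in\mathbb R.$$
A *profile* is a function $\varphi$ on $\mathbb R$ such that $\hat\varphi$ has compact support and bounded variation. For a profile $\varphi$ and a function $V$ on $\mathbb R^2$, define
$$(\mathfrak g_n\varphi)_k=\lambda_n^{-1/2}\,\hat\varphi\Big(\frac{k-\xi_n}{\lambda_n}\Big)e^{-ikx_n+ik^2t_n},$$
$$\mathcal G_nV(t,x)=\lambda_n^{1/2}e^{i\xi_n(x-x_n)-i\xi_n^2(t-t_n)}\,V\big(\lambda_n^2(t-t_n),\lambda_ny\big),$$
where $y\in[-\pi,\pi)$ is congruent to $x-x_n-2\xi_n(t-t_n)$ modulo $2\pi$. Then $\|\mathfrak g_n\varphi\|_2\to\|\varphi\|_2$, and
$$\|\mathcal G_nV\|_{L^6}\le\|V\|_{L^6},\qquad\|\lambda_n^2\mathcal G_nh\|_{L^{6/5}}\le\|h\|_{L^{6/5}},\qquad F(\mathcal G_nV)=\lambda_n^2\mathcal G_nF(V).$$

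The *relative parameters* of a second, primed, frame are
$$\Big(\log\frac{\lambda_n'}{\lambda_n},\ \frac{\xi_n'-\xi_n}{\lambda_n},\ \lambda_n^2(t_n'-t_n),\ \lambda_ny_n\Big),$$
where $y_n\in[-\pi,\pi)$ is congruent to $x_n'-x_n-2\xi_n(t_n'-t_n)$. The two frames are *orthogonal* if this vector tends to infinity.

**Lemma 8.3.** *For orthogonal frames, profiles $\varphi,\varphi'$ and $V,V'\in L^6(\mathbb R^2)$,*
$$\langle\mathfrak g_n\varphi,\mathfrak g_n'\varphi'\rangle\to0,\qquad\|\mathcal G_nV\,\mathcal G_n'V'\|_{L^3}\to0 .$$

*Proof.* By density we may take $V,V'\in C_c$. Passing to subsequences, we may assume that one parameter diverges and that the earlier ones are bounded.

If the first diverges, both quantities are $O((\lambda_{\min}/\lambda_{\max})^{1/2})$, by the size of the supports.

If the second diverges, the spectra are eventually disjoint. The supports of $\mathcal G_nV$ and $\mathcal G_n'V'$ meet only at times in a set of measure $O\big((\lambda_n|\xi_n-\xi_n'|)^{-1}+\lambda_n^{-3}\big)=o(\lambda_n^{-2})$. This gives the second limit.

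In the last two cases the space-time supports are eventually disjoint. If the third parameter diverges, Abel summation and Lemma 2.5 bound the inner product by $(\lambda_n^2|t_n'-t_n|)^{-1/2}+Q_n^{-1/2}$, up to a constant. If only the fourth diverges, Abel summation bounds it by $O((\lambda_n|y_n|)^{-1})$. ∎

**Lemma 8.4.** *Suppose that $\tau_n:=-\lambda_n^2t_n\to\tau_\infty\in[-\infty,\infty]$. For a profile $\varphi$ and $h\in L^{6/5}(\mathbb R^2)$, let*
$$V(\tau)=e^{i\tau\partial^2}\varphi-i\int_{\tau_\infty}^\tau e^{i(\tau-\tau')\partial^2}h(\tau')\,d\tau'.$$
*Then*
$$\big\|\mathcal G_nV-S(t)\mathfrak g_n\varphi+i\mathcal I\Pi_n(\lambda_n^2\mathcal G_nh)\big\|_{L^6_{J_n}}\to0 .$$

*Proof.* By (8.1) and the Strichartz estimates on $\mathbb R$, the upper limit is $O(\|\varphi\|_2+\|h\|_{L^{6/5}})$. By density we may therefore assume that $\hat\varphi$ and the spatial Fourier transform of $h$ are $C_c^\infty$.

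Define $\tilde{\mathcal G}_n$ like $\mathcal G_n$, but summing over all $y\in\mathbb R$ in the congruence class. Then $\lambda_n^2(\tilde{\mathcal G}_nh-\mathcal G_nh)\to0$ in $L^{6/5}$, and $\Pi_n\tilde{\mathcal G}_nh=\tilde{\mathcal G}_nh$ for large $n$. By Poisson summation,
$$S(t)\mathfrak g_n\varphi-i\mathcal I(\lambda_n^2\tilde{\mathcal G}_nh)=\tilde{\mathcal G}_nV+S(t)\mathfrak g_ne_n,\qquad e_n=-i\int_{\tau_n}^{\tau_\infty}e^{-i\tau\partial^2}h(\tau)\,d\tau .$$
The functions $\hat e_n$ have a fixed compact support and tend to $0$ uniformly. So the last term is negligible, by (8.1).

It remains to show that $\tilde{\mathcal G}_nV-\mathcal G_nV\to0$ in $L^6_{J_n}$. On $|t-t_n|\le R\lambda_n^{-2}$, this follows from the rapid decay of $V$ in space. On the complement, the norm of $\mathcal G_nV$ is at most $\|V\|_{L^6(|\tau|>R)}$.

Moreover, $e^{i\tau\zeta^2}\hat V(\tau,\zeta)$ has bounded variation and a fixed compact support in $\zeta$, uniformly in $\tau$. Hence
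$$\|\tilde{\mathcal G}_nV(t)\|_2\lesssim1,\qquad\|\tilde{\mathcal G}_nV(t)\|_{L^\infty}\lesssim\lambda_n^{-1/2}D_{C\lambda_n}(t-t_n).$$
By Lemma 2.5, the sixth power of the norm of $\tilde{\mathcal G}_nV$ on the complement is $O(R^{-1}+Q_n^{-1/2})$. We let $n\to\infty$ and then $R\to\infty$. ∎

*Proof of Proposition 8.2.* Put $\Theta_0=2M\,C(2M)$, with $C$ from Theorem 2.4, and let $\Theta=\Theta_0+2$. Suppose that the conclusion fails along a sequence $N_n\to\infty$. After translating and shortening the intervals, we have solutions $u_n$ on $J_n=[0,T_n]$ with $\|u_n\|_{L^6_{J_n}}=\Theta$.

Put $f_n=P_{\le N_n^2}u_n(0)$. The $H^\sigma$ bound gives $\|\Pi_nu_n(0)-f_n\|_2\to0$. Together with Lemma 8.1, used with exponent $\sigma/2$, it also gives $\|(1-\Pi_n)u_n\|_{L^6_{J_n}}\to0$. Hence
$$u_n=S(t)f_n-i\mathcal I\Pi_nF(u_n)+o(1)\quad\text{in }L^6_{J_n}.\tag{8.2}$$

*Linear decomposition.* Fix a small $\vartheta>0$, and apply (7.1) to $f_n$ in $[-4N_n^2,4N_n^2)$. Along a subsequence, the number of atoms is constant and their coefficients converge. Each sequence of atoms is $\mathfrak g_n\varphi_0$ for some frame, where $\hat\varphi_0=\mathbf 1_{[0,1)}$. We may also assume that any two of these frames are either orthogonal or have convergent relative parameters.

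If the relative parameters converge to $(\log\ell,\xi_*,t_*,y_*)$, then $\mathfrak g_n'\varphi_0=z_n\mathfrak g_n\varphi+o(1)$ in $L^2$. Here $|z_n|=1$ and
$$\hat\varphi(\zeta)=\ell^{-1/2}\mathbf 1_{[\xi_*,\xi_*+\ell)}(\zeta)\,e^{-iy_*\zeta+it_*\zeta^2}.$$
We take $z_n$ convergent and merge such frames. This yields finitely many pairwise orthogonal frames and profiles $\varphi^j$ with
$$f_n=\sum_j\mathfrak g_n^j\varphi^j+r_n+o(1)\quad\text{in }L^2.$$
Since $\|f_n-r_n\|_2\le2M$, Lemma 8.3 gives $\sum_j\|\varphi^j\|_2^2\le4M^2$. By Theorem 7.1,
$$\limsup_n\|S(t)r_n\|_{L^6_{J_n}}\lesssim\vartheta^{1/6}.$$

*Nonlinear profiles.* Along a further subsequence, $-(\lambda_n^j)^2t_n^j\to\tau^j_\infty\in[-\infty,\infty]$. Let $U^j$ be given by Theorem 2.4 for $(\varphi^j,\tau_\infty^j)$, and put $v_n=\sum_j\mathcal G_n^jU^j$. By Lemma 8.3 and Hölder's inequality,
$$\limsup_n\|v_n\|_{L^6}^6\le\sum_j\|U^j\|_{L^6}^6\le\Theta_0^6,\qquad\Big\|F(v_n)-\sum_jF(\mathcal G_n^jU^j)\Big\|_{L^{6/5}}\to0 .$$
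Apply Lemma 8.4 with $h=F(U^j)$, and compare with (8.2). We find
$$u_n-v_n=-i\mathcal I\Pi_n\big(F(u_n)-F(v_n)\big)+\mathfrak e_n,\qquad\limsup_n\|\mathfrak e_n\|_{L^6_{J_n}}\lesssim\vartheta^{1/6}.$$

*Stability.* Cut $J_n$ into $m$ consecutive intervals on which $u_n$ and $v_n$ have small $L^6$ norm. For large $n$, the number $m$ depends only on $\Theta$ and on the constant in (8.1), and not on $\vartheta$. Let $d_i$ be the $L^6$ norm of $u_n-v_n$ on the $i$-th interval. By (8.1) and Hölder's inequality,
$$d_i\le\|\mathfrak e_n\|_{L^6_{J_n}}+\tfrac12\sum_{i'\le i}d_{i'} .$$
Therefore $\|u_n-v_n\|_{L^6_{J_n}}\le2^{m+1}\|\mathfrak e_n\|_{L^6_{J_n}}$. For $\vartheta$ small enough this gives $\limsup\|u_n\|_{L^6_{J_n}}\le\Theta_0+1<\Theta$, a contradiction. ∎

### 8.3. Proof of Theorem 1.1

Let $0<\sigma<1$, the case $\sigma\ge1$ being classical. By Theorem 2.2 and density, it is enough to prove the stated bound for smooth solutions with $\|u_0\|_{H^\sigma}\le R$. Fix $0<\varepsilon<\sigma/5$. Constants may depend on $\sigma,R,\varepsilon$.

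For dyadic $N$, define
$$\mathcal E_N(u)=\sum_{\Lambda\ge N}\Lambda^{2\sigma-2}\,\mathcal H(P_{\le\Lambda}u).$$
Since $\|v\|_{L^6}^6\lesssim\|v\|_2^4\|v\|_{H^1}^2$, we have $\mathcal E_N(u_0)\le B$ for some $B\ge1$ independent of $N$.

Suppose that $\mathcal E_N(u(t))\le2B$ on an interval $J$ with $|J|\le N^{-\varepsilon}$. Using the conservation of mass, we get on $J$
$$\|P_{\le\Lambda}u\|_{H^1}\lesssim\Lambda^{1-\sigma}\quad(\Lambda\ge N),\qquad\|u\|_{H^\sigma}\lesssim N^{\sigma(1-\sigma)} .\tag{8.3}$$
For large $N$, Proposition 8.2 therefore gives $\|u\|_{L^6_J}\lesssim1$.

Fix $\Lambda\ge N$, and put $P=P_{\le\Lambda}$ and $K=\Lambda^{1-\sigma}$. In the notation of Lemma 8.1, (8.3) gives $a_\nu\lesssim K/\nu$ for $\nu\le\Lambda$, and $a_\nu\lesssim\nu^{-\sigma}$ for $\nu\ge\Lambda$. By that lemma and Bernstein's inequality, for $\nu\le\Lambda$,
$$\|P_{>\nu}u\|_{L^6_J}\lesssim\Lambda^\varepsilon\frac K\nu,\qquad\|\partial_xP_{\le\nu}u\|_{L^6_J}\lesssim\Lambda^{2\varepsilon}K,\qquad\|\partial_x^2Pu\|_{L^6_J}\lesssim\Lambda^{1+\varepsilon}K .\tag{8.4}$$
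Moreover $\|Pu\|_{L^\infty}\lesssim K^{1/2}$, so $\|F(Pu)\|_{L^6_J}\lesssim K^2\le\Lambda K$.

The function $Pu$ solves (NLS) with the forcing term $\mathcal C=PF(u)-F(Pu)$. Hence
$$\int_J\Big|\frac d{dt}\mathcal H(Pu)\Big|\,dt\le\big\|-\partial_x^2Pu+F(Pu)\big\|_{L^6_J}\|\mathcal C\|_{L^{6/5}_J}\lesssim\Lambda^{1+\varepsilon}K\,\|\mathcal C\|_{L^{6/5}_J}.\tag{8.5}$$

Write $u=u_l+u_h$ with $u_l=P_{\le\Lambda/32}u$, so that $Pu=u_l+Pu_h$, and expand $\mathcal C$.

- The terms without $u_h$ cancel, because $PF(u_l)=F(u_l)$.
- The terms with at least two factors $u_h$ are $O(\|u_h\|_{L^6_J}^2)$ in $L^{6/5}_J$.
- The other terms are commutators $P(qz)-qPz$, where $z\in\{u_h,\bar u_h\}$ and $q$ is quartic in $u_l,\bar u_l$. The kernel of $P$ has first moment $O(\Lambda^{-1})$. Their norm is thus at most a constant times
$$\Lambda^{-1}\|\partial_xq\|_{L^{3/2}_J}\|u_h\|_{L^6_J}\lesssim\Lambda^{-1}\|\partial_xu_l\|_{L^6_J}\|u_h\|_{L^6_J}.$$

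By (8.4), $\|\mathcal C\|_{L^{6/5}_J}\lesssim\Lambda^{3\varepsilon}(K/\Lambda)^2=\Lambda^{3\varepsilon-2\sigma}$. So (8.5) is $O(\Lambda^{2-2\sigma}\Lambda^{4\varepsilon-\sigma})$. Summing over $\Lambda\ge N$, the variation of $\mathcal E_N(u(t))$ on $J$ is $O(N^{4\varepsilon-\sigma})$.

A continuity argument now shows that, for large $N$, we have $\mathcal E_N(u(t))\le2B$ for all $|t|\le cN^{\sigma-5\varepsilon}$. Given $t$, take $N$ to be a large multiple of $\langle t\rangle^{1/(\sigma-5\varepsilon)}$. Then (8.3) gives
$$\|u(t)\|_{H^\sigma}\lesssim\langle t\rangle^{\frac{\sigma(1-\sigma)}{\sigma-5\varepsilon}}.$$
Since $\varepsilon$ is arbitrarily small, Theorem 1.1 follows. ∎
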